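# Branching of convex gradient flows in normed spaces and of characteristics inside shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smooth, strongly convex norms on $\mathbb R^n$ for which every convex function has a unique gradient flow. Uniqueness holds if and only if $n\le2$ or the unit ball is an ellipsoid. It also fails in $L^r$ for $r\ne2$. The same construction answers the uniqueness question for the Khanin–Sobolevski trajectories of $\phi_t+H(\nabla\phi)=0$ in $\mathbb R^d$: they are always unique if and only if $d\le2$ or $H$ is quadratic.

## 1. Problems and results

### Gradient flows

Let $E$ be a reflexive space with a strictly convex norm, and let $J=D(\frac12\|\cdot\|_*^2):E^*\to E$. A *gradient curve* of a continuous convex function $f:E\to\mathbb R$ is an absolutely continuous curve with
$$\dot x(t)=J(p(t)),\qquad -p(t)\in\partial f(x(t))\qquad\text{for a.e. }t.$$
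These are De Giorgi's curves of maximal slope [1, §1.4]. Is such a curve determined by its initial point?

In Hilbert spaces it is [5]. The metric theory of Ambrosio, Gigli and Savaré [1] gives uniqueness under Hilbert-like assumptions on the distance and leaves normed spaces open. Without strict convexity there are trivial counterexamples [15, Remark 4.1]. Ohta and Sturm [15] showed that contractivity can fail for strictly convex norms. Ohta [14] proved that contractivity characterizes inner products, and discussed possible weaker forms of it. To my knowledge, uniqueness itself has remained open, even in finite dimensions.

A *Minkowski norm* on $\mathbb R^n$ is a positively homogeneous function which, away from $0$, is positive and smooth and has a square with positive definite Hessian. It need not be symmetric. Write $C^{1,1-}=\bigcap_{\alpha<1}C^{1,\alpha}_{\rm loc}$.

**Theorem A.**

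1. Let $\mathbb R^n$ carry a strictly convex, possibly asymmetric norm. If $n\le2$, or if the unit ball is an ellipsoid with any centre, then the gradient curves of every convex $f:\mathbb R^n\to\mathbb R$ are determined by their initial points.
2. For every other Minkowski norm on $\mathbb R^n$, some convex $f\in C^{1,1-}$ has two different $C^1$ gradient curves with the same initial point.
3. The conclusion of (2) also holds in every $L^r$ space of dimension at least $3$, for $1<r<\infty$ and $r\ne2$.

Thus, for $n\ge3$, uniqueness characterizes Randers norms among Minkowski norms, and Euclidean norms among symmetric Minkowski norms. The regularity in (2) is optimal on the Hölder scale, because $J$ is then Lipschitz and $f\in C^{1,1}$ gives uniqueness. Parts (2) and (3) also exclude every weak contraction estimate $\|x_1(t)-x_2(t)\|\le C(f,t)\|x_1(0)-x_2(0)\|$.

### Characteristics inside shocks

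Let $H\in C^\infty(\mathbb R^d)$ be superlinear with $D^2H>0$, and let $L$ be its Legendre transform. Let $\phi$ be a Lipschitz viscosity solution of
$$\phi_t+H(\nabla\phi)=0\qquad\text{in }(0,\infty)\times\mathbb R^d .$$
Let $(q^\#,p^\#)(t,x)$ minimize $q+H(p)$ over the space-time superdifferential $D^+\phi(t,x)$. A *strict characteristic* is a Lipschitz curve with $\dot x=\nabla H(p^\#(t,x))$ a.e. This velocity is the admissible velocity of Khanin and Sobolevski [12].

Khanin and Sobolevski proved that such trajectories exist and raised the question of their uniqueness. The general existence theory is due to Cannarsa, Cheng, Hong and Wang [7]. Uniqueness is known for Hamiltonians quadratic in $p$ (Bogaevsky [3], Cannarsa and Yu [9]). Cannarsa and Cheng [6] obtained a uniqueness result for stationary equations in the plane. The 2026 survey of Cheng and Hong [10] lists the general question as open.

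**Theorem B.**

1. If $d\le2$, or if $H$ is a quadratic polynomial, then at most one strict characteristic issues forward from each $(t_0,x_0)$ with $t_0>0$.
2. For every other $H$, there is a concave Lipschitz initial datum of class $C^{1,1}$ whose solution has two different $C^1$ strict characteristics issuing from $(1,0)$. Both consist of singular points.

Apart from the Euclidean, quadratic and one-dimensional cases, Theorems A and B are new to my knowledge. I make no claim about $C^2$ initial data in B(2), or about which curves the vanishing viscosity limit selects.

## 2. The method

Boulmezaoud, Daniilidis and Lê [4] prove that a continuous function bounded below is convex if a power of its slope is convex. They follow a convexity defect along two descent curves and control its derivative by the slopes alone. Our argument resembles theirs, with a tangent-plane defect in place of their midpoint defect.

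Let $u$ be semiconcave and let $Z$ be a Lipschitz curve. For a.e. $t$, *every* $Q\in D^+u(Z(t))$ satisfies $(u\circ Z)'=Q\cdot\dot Z$. This follows from the supergradient inequality, used forwards and backwards in time. Hence, for an affine function $\ell$ with gradient $P$,
$$\frac d{dt}(\ell-u)(Z(t))=(P-Q)\cdot\dot Z. \tag{2.1}$$
Suppose $\dot Z=\nabla\mathcal H(Q)$ with $\mathcal H$ convex. Then the right side is the slope difference $\mathcal H(P)-\mathcal H(Q)$ minus the gap in Young's inequality.

For non-uniqueness, we prescribe two curves and the slope along them, and use (2.1) to show that the data come from a concave function. For uniqueness, we use the sign of the defect to compare the slopes of two given curves. Durand-Cartagena and Lemenant [11] earlier used convex extension to realize a single prescribed curve as a Euclidean gradient curve.

## 3. The branching construction

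Let $F(w,e)$ be smooth near $(w_0,0)\in\mathbb R^2\times\mathbb R$, with $A:=D_w^2F>0$ and $F_e>0$. Use $(w,e)$ as local coordinates for a covector $P\in\mathbb R^3$, and set
$$P=(-F(w,e),\,w),\qquad V(P)=(1,v),\qquad v=\nabla_wF(w,e).$$
The vector $V$ is normal to the surfaces $e=\text{const}$. In the applications, $e$ is the amount of slope lost since the start.

**Proposition 1.** Suppose that at $(w_0,0)$ the quadratic form $D_w^2F$ does not divide the cubic form $D^3_wF$. Then there are a concave $u\in C^{1,1-}(\mathbb R^3)$ and two $C^1$ solutions $X,Y:[0,t_*]\to\mathbb R^3$ of
$$\dot Z=V(\nabla u(Z)),\qquad Z(0)=0,$$
with $X(t)\ne Y(t)$ for a sequence of times $t\downarrow0$. Along both curves, the coordinates of $\nabla u$ stay in any prescribed neighbourhood of $(w_0,0)$.

The gradient will run around many small loops. A loop of size $\epsilon$ costs $o(\epsilon)$ in slope but multiplies the separation of the curves by about $1+c\epsilon$. So a finite loss of slope produces infinite amplification.

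**Proof.** We may translate $w$, which changes $u$ by a linear function. We may also make dual linear changes of variables and rescale $e$. So assume $w_0=0$, $A(0,0)=I$ and $F_e(0,0)=1$.

On the unit circle, the cubic form $\mathcal C=D_w^3F(0,0)$ has only first and third harmonics. The third is nonzero by hypothesis. After a rotation,
$$\mathcal C(\cos\theta,\sin\theta)=\beta\cos3\theta+\beta'\cos\theta+\beta''\sin\theta,\qquad\beta>0.$$

For two covectors $P,P'$, let $\Delta$ denote the value at $P'$ minus the value at $P$. As their coordinates tend to $(0,0)$, Taylor's formula gives
$$b:=(P-P')\cdot V(P)=(1+o(1))\Delta e+(\tfrac12+o(1))|\Delta w|^2,\tag{3.1}$$
$$(P-P')\cdot V(P')=(1+o(1))\Delta e-(\tfrac12+o(1))|\Delta w|^2.\tag{3.2}$$

**Step 1: a chain of covectors.** The chain consists of stages $\dots,k_0+2,k_0+1,k_0$, in this order, where $k_0$ is large. Below, $o(1)$ refers to $k\to\infty$, and implicit constants are independent of $k$. In stage $k$ put
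$$N=4^k,\qquad \lambda=8^{-k},\qquad a=k^{-4}\lambda,\qquad \sigma=2^{-k^2}.$$
Stage $k$ starts at $(w,e)=(0,\sum_{i>k}i^{-2})$. It consists of $k^22^k$ loops of $N$ moves each.

Let $\theta_j=2\pi j/N$ and $\xi_j=(\cos\theta_j,\sin\theta_j)$. In move $j$ of a loop, $1\le j\le N$, write
$$\xi=\xi_{j-1},\qquad\xi'=\xi_j,\qquad\eta=\xi+10(\xi'-\xi).$$
The move consists of two steps:

* a *turn*, with $\Delta w=\sigma\eta$ and $\Delta e=\kappa\sigma^2$;
* a *slide*, with $\Delta w=\lambda(2+\cos3\theta_j)\xi'$ and $\Delta e=a-\kappa\sigma^2$.

The number $\kappa\in[9,10]$ is chosen below. Whatever its value, $w$ returns to $0$ after each loop, and stage $k$ raises $e$ by exactly $k^{-2}$. So the stages fit together. In stage $k$ we have $|w|\lesssim2^{-k}$ and $e\lesssim1/k$.

In a turn, $\Delta v=\sigma A\eta+O(\sigma^2)$, so $\sigma\,\xi'\cdot\Delta v=(1+o(1))\sigma^2$. By (3.1), $b=(\kappa+\frac12+o(1))\sigma^2$. The intermediate value theorem therefore gives $\kappa\in[9,10]$ with
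$$b=10\,\sigma\,\xi'\cdot\Delta v.\tag{3.3}$$

**Step 2: amplification.** Attach a vector $\zeta\in\mathbb R^2$ to each point of the chain, subject at each step to the rule
$$\zeta'=\zeta+\tau\,\Delta v,\qquad \tau=-\frac{\Delta w\cdot\zeta}{b}.\tag{3.4}$$

Suppose that $\zeta=r\xi^\perp$ before a turn, with $r>0$. Then $\Delta w\cdot\zeta=10\sigma\,\xi'\cdot\zeta$, so (3.3) gives $\xi'\cdot\zeta'=0$. Write $\zeta'=r'\xi'^\perp$. Since $\zeta'-\zeta$ is parallel to $\Delta v$,
$$\frac{r'}r=\frac{\xi\cdot\Delta v}{\xi'\cdot\Delta v}=\frac{A\xi\cdot\eta}{A\xi'\cdot\eta}+O(\sigma)>0.$$
In the following slide $\Delta w\cdot\zeta'=0$, so $\tau=0$ and $\zeta'$ is unchanged. We can thus solve (3.4) backwards along the whole chain from a final value $r_*\xi_0^\perp$, $r_*>0$.

Measure $\zeta=r\xi^\perp$ by $M=r(A\xi\cdot\xi)^{1/2}$, with $A$ evaluated at the current point. In a turn,
$$\frac{M'}M=\frac{\cos\angle_A(\xi,\eta)}{\cos\angle_A(\xi',\eta)}+O(\sigma)=1+O(N^{-2}),$$
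where the angles are taken in the inner product $A$. In a slide only $A$ changes, and $\Delta e=o(\lambda)$. Hence
$$\log\frac{M'}M=\frac\lambda2\big[(2+\cos3\theta_j)\,\mathcal C(\xi_j)+o(1)\big].$$
We have $\sum_j(2+\cos3\theta_j)\mathcal C(\xi_j)=\beta N/2$. So one loop increases $\log M$ by
$$N\lambda\big(\tfrac\beta4+o(1)\big)+O(N^{-1})=2^{-k}\big(\tfrac\beta4+o(1)\big).$$
Stage $k$ therefore increases $\log M$ by at least $\beta k^2/5$. Throughout stage $k$,
$$0<|\zeta|\lesssim r_*\exp\Big(-\frac\beta5\sum_{k_0\le i<k}i^2\Big).$$
In a turn $|\tau|\le2|\zeta|/\sigma$, while $a\sigma\ge\exp(-Ck^2)$. We may thus fix $r_*$ so small that
$$|\tau|\le a\quad\text{in every step.}\tag{3.5}$$

**Step 3: the slope loss dominates the Young gap.** Join consecutive covectors by straight segments in $\mathbb R^3$. Add the initial limit point, with coordinates $(0,0)$, and call the resulting path $\mathcal P$. On a segment $P_s=P+s(P'-P)$, $0\le s\le1$,
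$$F_e\,\frac{de}{ds}=(P-P')\cdot V(P_s)=b-\Delta w\cdot\big(v(P_s)-v(P)\big).$$
On a slide the last term is $O(\lambda^2)=o(a)$. On a turn the formula first gives $de/ds=O(\sigma^2)$, and hence $v(P_s)-v(P)=s\sigma A\eta+O(\sigma^2)$. Therefore
$$\frac{de}{ds}=(1+o(1))a\ \text{ on slides},\qquad \frac{de}{ds}=(10-s+o(1))\sigma^2\ge8\sigma^2\ \text{ on turns}.\tag{3.6}$$
In particular, $e$ increases strictly along $\mathcal P$.

Now let $P,P'$ be any two points of $\mathcal P$, the later one in stage $k$. We claim that $|\Delta w|^2\le\frac12|\Delta e|$.

*Long arcs.* Suppose the arc between them contains exactly $m\ge1$ complete slides, possibly infinitely many. If it contains all of stage $k+1$, then $|\Delta e|\gtrsim k^{-2}$. Otherwise it lies in stages $k$ and $k+1$, and then $|\Delta w|\lesssim m\lambda$ and $|\Delta e|\gtrsim ma$. In both cases
$$|\Delta w|\lesssim\min\{2^{-k},\,k^4|\Delta e|\},\tag{3.7}$$
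which implies the claim.

*Short arcs.* Suppose the arc contains no complete slide. Then it meets at most two slides and one turn. The slides move $w$ by an amount $\alpha_1\lesssim\min\{\lambda,k^4|\Delta e|\}$. By (3.6), the turn moves $w$ by an amount $\alpha_2$ with $\alpha_2^2\le(\frac18+o(1))|\Delta e|$. So $|\Delta w|^2\le2\alpha_1^2+2\alpha_2^2\le\frac12|\Delta e|$.

By the claim and (3.2), for all $P,P'\in\mathcal P$,
$$(P-P')\cdot V(P')\ \text{ has the sign of }\Delta e\text{ and modulus at least }\tfrac12|\Delta e|.\tag{3.8}$$

**Step 4: two curves with the same tangent planes.** Give the steps consecutive time slots of length $3a$. Stage $k$ takes time $6k^{-2}$, so the slots fill a bounded interval $(0,t_*]$.

Define $P^X(t)$ by traversing each step at constant speed during the middle third of its slot, and resting otherwise. Define $P^Y(t)$ in the same way, but traverse each step earlier by its signed time $\tau$. This is possible by (3.5). Both functions extend continuously to $t=0$. For $Z\in\{X,Y\}$ set
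$$Z(t)=\int_0^tV(P^Z)\,ds,\qquad U^Z(t)=\int_0^tP^Z\cdot\dot Z\,ds .$$

Over one slot, $Y-X$ changes by $(0,\tau\Delta v)$. Both $Y-X$ and $\zeta$ tend to $0$ as $t\downarrow0$. By (3.4), it follows that $Y-X=(0,\zeta)\ne0$ at the endpoints of every slot.

While a step from $P$ to $P'$ is being traversed,
$$Y(t-\tau)-X(t)=(0,\zeta)-\tau V(P).$$
The product of this vector with $P-P'$ is $-\Delta w\cdot\zeta-\tau b=0$.

The intercept $U^Z-P^Z\cdot Z$ has derivative $-\dot P^Z\cdot Z$. So the two intercepts are constant during rests, and have equal increments along corresponding parts of each step. Both tend to $0$ as $t\downarrow0$. Consequently, the affine function
$$\ell_P(z)=U^Z(t)+P\cdot(z-Z(t)),\qquad\text{where }P=P^Z(t),$$
depends only on $P\in\mathcal P$, and not on $Z$ or $t$.

**Step 5: concavity and extension.** Fix $P\in\mathcal P$, $Z\in\{X,Y\}$ and a time $t$. Put $P'=P^Z(t)$ and $\rho=|P-P'|$. Choose $t_1$ with $P^Z(t_1)=P$, and let $I$ be the interval between $t_1$ and $t$. As in (2.1), and by (3.8),
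$$\mathcal D:=\ell_P(Z(t))-U^Z(t)=\int_{t_1}^t(P-P^Z)\cdot V(P^Z)\,ds\ \ge\ \frac12\int_I|e(P^Z(s))-e(P)|\,ds.$$
We claim that for each $\varepsilon\in(0,1]$ there is $c_\varepsilon\in(0,1]$ such that
$$\mathcal D\ge c_\varepsilon\rho^{2+\varepsilon}.\tag{3.9}$$

By (3.6), $e(P^Z(\cdot))$ is $2$-Lipschitz, so $\mathcal D\ge|\Delta e|^2/8$. For a long arc, (3.7) gives $\rho^{1+\varepsilon/2}\lesssim_\varepsilon|\Delta e|$, and (3.9) follows.

A short arc contains a piece of a single step with length at least $\rho/3$. Let this piece be a fraction $s$ of that step. Integrate over the corresponding time interval, of length $sa$, using (3.6) and the monotonicity of $e$.

* If the step is a slide, then $\mathcal D\gtrsim s^2a^2\gtrsim k^{-8}\rho^2$ and $\rho\lesssim8^{-k}$.
* If it is a turn, then $\mathcal D\gtrsim as^2\sigma^2\gtrsim k^{-4}8^{-k}\rho^2$ and $\rho\lesssim2^{-k^2}$.

Both cases give (3.9).

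The function $\psi(\rho)=\sup_\varepsilon c_\varepsilon\rho^{1+\varepsilon}$ is a convex increasing bijection of $[0,\infty)$, and $\mathcal D\ge\rho\psi(\rho)$. This inequality also shows that the data $(U^Z,P^Z)$ agree at any common point of the two curves. We now use the following consequence of the extension theorem of Azagra, Le Gruyer and Mudarra [2, §4].

> Let $\psi$ be a convex increasing bijection of $[0,\infty)$ and let $\Gamma\subset\mathbb R^n$. Suppose $f:\Gamma\to\mathbb R$ and $G:\Gamma\to\mathbb R^n$ satisfy $f(x)\ge f(y)+G(y)\cdot(x-y)+\rho\psi(\rho)$ for all $x,y\in\Gamma$, where $\rho=|G(x)-G(y)|$. Then $f$ has a convex $C^1$ extension to $\mathbb R^n$ whose gradient extends $G$ and has modulus of continuity $C\psi^{-1}$.

Apply this to $(-U^Z,-P^Z)$ on the union of the two curves, and let $u$ be the negative of the extension. Since $\psi^{-1}(s)\le(s/c_\varepsilon)^{1/(1+\varepsilon)}$ for every $\varepsilon$, we have $u\in C^{1,1-}$. Finally $\nabla u(Z(t))=P^Z(t)$, so both curves solve the equation. ∎

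## 4. Non-uniqueness in Theorems A and B

The hypothesis of Proposition 1 fails everywhere only on quadrics. This is the classical theorem of Maschke, Pick and Berwald (see [13]). We include a proof of the version we need.

**Lemma 2.** Let $F$ be smooth on a convex open subset of $\mathbb R^m$, $m\ge2$, with $D^2F>0$. Suppose that $D^2F$ divides $D^3F$ at every point. Then there are a constant $c$ and an affine function $\ell$ such that $cF+\ell>0$ and $\frac c2F^2+\ell F$ is a polynomial of degree at most $2$. In particular, the graph of $F$ lies in a quadric.

**Proof.** By hypothesis $F_{ijk}=\omega_iF_{jk}+\omega_jF_{ik}+\omega_kF_{ij}$ for some covector field $\omega$. Contracting with the inverse Hessian $F^{jk}$ gives $\partial_i\log\det D^2F=(m+2)\omega_i$. So $\chi=(\det D^2F)^{-1/(m+2)}$ satisfies
$$\chi F_{ijk}+\chi_iF_{jk}+\chi_jF_{ik}+\chi_kF_{ij}=0.$$
Differentiate in the $l$-th variable and antisymmetrize in $k,l$:
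$$\chi_{il}F_{jk}+\chi_{jl}F_{ik}=\chi_{ik}F_{jl}+\chi_{jk}F_{il}.$$
Contracting with $F^{jk}$ gives $\chi_{il}=cF_{il}$ for a function $c$. Symmetry of third derivatives gives $c_kF_{il}=c_lF_{ik}$, hence $(m-1)c_k=0$. So $c$ is constant and $\chi=cF+\ell$ with $\ell$ affine. Along every line, $(\frac c2F^2+\ell F)'''=\chi F'''+3\chi'F''=0$. ∎

### Proof of Theorem A(2) and A(3)

We first find a point of the dual unit sphere at which divisibility fails.

In case (2), the dual sphere is smooth and positively curved. By polarity it is not an ellipsoid. Near each point it is a graph $q=-F(w)$ with $D^2F>0$, in linear coordinates for which $\partial_q\|\cdot\|_*>0$. Suppose divisibility held in all these charts. By Lemma 2 the sphere would lie locally in quadrics. A quadric containing a positively curved piece is irreducible, and so is determined by that piece. By connectedness the sphere would lie in a single quadric. Being compact, it would be an ellipsoid, a contradiction.

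So at some point the function $\xi\mapsto D^3F[\xi,\xi,\xi]/D^2F[\xi,\xi]$ is not linear. It is odd and homogeneous of degree one, so it fails to be additive on some two-dimensional subspace. Restrict $w$ to the parallel plane through that point.

In case (3), $E^*$ contains $\ell_3^{s}$ isometrically, where $s\neq2$ is the conjugate exponent. The surface $p_1^s+p_2^s+p_3^s=1$, $p_i>0$, is a smooth, positively curved graph over a convex domain. If it lay in a quadric, its boundary arc $p_1^s+p_2^s=1$ would lie in a nondegenerate conic. This is impossible, because the curvature of the arc tends to $0$ or $\infty$ at $(1,0)$. By Lemma 2, divisibility fails somewhere.

In both cases we obtain an affine map $\Lambda P=\bar p+\Lambda_0P$ from $\mathbb R^3$ into $E^*$ with the following property. For $\mathcal N(P)=\|\Lambda P\|_*$, the equation
$$\mathcal N(-F(w,e),w)=1-e$$
locally defines a function $F$ satisfying the hypotheses of Proposition 1. Here $F_e=1/\mathcal N_q>0$ and $V=\nabla\mathcal N/\mathcal N_q$.

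Take $u,X,Y$ from Proposition 1. Reparametrize each curve so that $\dot Z=(\mathcal N\nabla\mathcal N)(\nabla u(Z))$. The curves remain different on every initial interval, because their first coordinate is the old time.

Let $\pi:E\to\mathbb R^3$ be the transpose of $\Lambda_0$. By the chain rule, $\pi J(\Lambda P)=(\mathcal N\nabla\mathcal N)(P)$. Set
$$f(x)=-\langle\bar p,x\rangle-u(\pi x),\qquad x^Z(t)=\int_0^tJ\big(\Lambda\nabla u(Z(s))\big)\,ds.$$
Then $f\in C^{1,1-}$ is convex. Since $J$ is continuous in these spaces, $x^Z$ is $C^1$. Moreover $\pi x^Z=Z$, and hence $\dot x^Z=J(-Df(x^Z))$. So $x^X$ and $x^Y$ are different gradient curves starting at $0$. ∎

In $\mathbb R^n$, adding $(|x|-R)_+^2$ for large $R$ makes $f$ coercive without affecting the two curves. They then extend to all positive times by Peano's theorem.

### Proof of Theorem B(2)

Since $H$ is not quadratic, the restriction of $L$ to some affine two-dimensional plane is not quadratic. Linear changes of $x$ and Galilean changes $x\mapsto x-tv_0$ preserve the problem. So assume that this plane is $\mathbb R^2\times\{0\}$. Write $x=(x',x'')$ and $p=(w,z)$ in $\mathbb R^2\times\mathbb R^{d-2}$.

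The function $H_0(w)=\min_zH(w,z)$ is the Legendre transform of $L(\cdot,0)$. It is smooth, superlinear and not quadratic, and $D^2H_0>0$.

The conclusion of Lemma 2 cannot hold for $H_0$ on $\mathbb R^2$. If $c\ne0$, then $(cH_0+\ell)^2$ has degree at most $2$, contradicting superlinearity. If $c=0$, then $\ell>0$ is constant and $H_0$ is quadratic. So Proposition 1 applies at some $w_0$ to
$$F(w,e)=H_0(w)+1+e.$$

With $\mathcal P$ and $\ell_P$ as in its proof, define
$$\Phi(t,x',x'')=\min\big\{\ell_P(t,x')+z\cdot x''\ :\ P=(q,w)\in\mathcal P,\ \ q+H(w,z)=0\big\}.$$
This is the minimum of a compact family of affine solutions. It is therefore concave and Lipschitz, and it is a viscosity solution because $H$ is convex.

Let $Z\in\{X,Y\}$. Write $(Z(t),0)=(t,\gamma(t))$ and $P^Z(t)=(q,w)$. Since $-q>H_0(w)$, the set $\{z:H(w,z)\le-q\}$ is a convex body, and its interior contains the minimizer $z_*$ of $H(w,\cdot)$.

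We have $\Phi(t,\gamma(t))=u(Z(t))$. Every boundary point $z$ of the body gives a supergradient $(q,w,z)$ of $\Phi$ at $(t,\gamma(t))$. So this point is singular. By convexity, $(q,p)$ with $p=(w,z_*)$ is also a supergradient. Moreover
$$\nabla H(p)=(\nabla H_0(w),0)=\dot\gamma(t).$$
For $t<t_*$, any $(q',p')\in D^+\Phi(t,\gamma(t))$ satisfies $q'+p'\cdot\dot\gamma\ge\frac d{dt}\Phi(t,\gamma)=q+p\cdot\dot\gamma$. Hence
$$q'+H(p')\ge q'+H(p)+(p'-p)\cdot\dot\gamma\ge q+H(p).$$
Thus $p=p^\#$, and both curves are strict characteristics of $\Phi$.

It remains to produce the initial datum. The function $c(p)=\sup_x(\Phi(0,x)-p\cdot x)$ is convex and lower semicontinuous, with bounded domain. Hopf's formula
$$\phi(t,x)=\min_p\{p\cdot x+c(p)+(1-t)H(p)\}$$
defines a concave Lipschitz viscosity solution. Since $c+H$ is strongly convex, $\phi(0,\cdot)\in C^{1,1}$. Since $\phi(1,\cdot)=\Phi(0,\cdot)$, uniqueness of viscosity solutions gives $\phi(1+t,\cdot)=\Phi(t,\cdot)$ for $t\ge0$. ∎

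## 5. Proof of Theorem A(1)

Put $u=-f$ and $\nu=\nabla\|\cdot\|_*$, so that $J(p)=\|p\|_*\nu(p)$ for $p\neq0$. Then $\langle p',\nu(p)\rangle\le\|p'\|_*$, with equality for $p'=p$. The slope
$$S(x)=\min\{\|p\|_*:p\in D^+u(x)\}$$
is lower semicontinuous.

Along a gradient curve, at a.e. time, every $p'\in D^+u(x(t))$ satisfies $\langle p',\dot x\rangle=\|p(t)\|_*^2$. So $\|p(t)\|_*=s(t):=S(x(t))$ a.e.

Apply (2.1) to the tangent plane given by a minimal supergradient at $x(t)$. For every $t$ and $h>0$,
$$0\le\int_t^{t+h}s(\tau)\big(s(t)-s(\tau)\big)\,d\tau\le\frac12\int_t^{t+h}\big(s(t)^2-s(\tau)^2\big)\,d\tau.$$
Hence the last minimum point of $s$ on any compact interval is the right endpoint. So $s$ is nonincreasing. Being lower semicontinuous, it is also right-continuous.

It suffices to show that two gradient curves $x_1,x_2$ starting at $x_0$ agree for a short time. If $S(x_0)=0$, both are constant. Otherwise their slopes $s_1,s_2$ are bounded away from zero for a short time. We may then reparametrize each curve by a bi-Lipschitz time change, since the original time is recovered from $\frac d{dt}u(x_i)=S(x_i)^2$. After reparametrization, write $\zeta=x_2-x_1$.

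**Ellipsoids.** This case includes $n=1$. Choose coordinates in which the dual ball is $\{|p-c|\le1\}$, with $|c|<1$. Then $\nu(p)$ is a positive multiple of $p-\|p\|_*c$. Reparametrize so that
$$\dot x_i=p_i-s_ic=\vartheta_i\,\nu(p_i),\qquad\vartheta_i\ge\vartheta_0>0.$$

The quantity $g=\langle p_1-p_2,\zeta\rangle$ is the sum of the two nonnegative tangent-plane defects between $x_1(t)$ and $x_2(t)$. Following the tangent plane at $x_i(t)$ along $x_j$, we get from (2.1)
$$0\le g(t)+\int_t^{t+h}\vartheta_j(\tau)\big(s_i(t)-s_j(\tau)\big)\,d\tau .$$
By monotonicity, $s_j(t+h)-s_i(t)\le g(t)/(\vartheta_0h)$. Therefore
$$|s_1(t)-s_2(t)|\le\frac{g(t)}{\vartheta_0h}+\delta(t),\qquad\delta(t)=\sum_i\big(s_i(t)-s_i(t+h)\big).$$

Suppose $m=\max_{[0,T]}|\zeta|>0$, and take $h=m/\vartheta_0$. On $[0,T]$,
$$\tfrac12\tfrac d{dt}|\zeta|^2=-g+(s_1-s_2)\,c\cdot\zeta\le m\delta .$$
Integration gives
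$$\tfrac12m^2\le\frac{m^2}{\vartheta_0}\sum_i\big(s_i(0)-s_i(T+h)\big).$$
For small $T$ this contradicts right-continuity.

**The plane.** Let $W_0$ be the compact convex set of minimal supergradients at $x_0$. The dual norm is constant on $W_0$, so $\langle p,\nu(p')\rangle=S(x_0)>0$ for $p,p'\in W_0$. Choose a compact convex neighbourhood $W$ of $W_0$ on which all these products remain positive. The cone $K=[0,\infty)W$ is closed, and $K\cap(-K)=\{0\}$.

For nonzero $p,p'\in K$,
$$\det(p,p')\det(\nu(p),\nu(p'))=\|p\|_*\|p'\|_*-\langle p,\nu(p')\rangle\langle p',\nu(p)\rangle\ge0,\tag{5.1}$$
and $\det(p,p')=0$ implies $\nu(p)=\nu(p')$.

Since $\|p_i\|_*\le S(x_0)$ and $D^+u$ has closed graph, $p_i(t)\in W$ for a.e. small $t$. Parametrize both curves by the value of $u$. Concavity gives $\langle p_1,\zeta\rangle\ge0\ge\langle p_2,\zeta\rangle$. So some point of the segment $[p_1,p_2]$ annihilates $\zeta$. Thus $\zeta^\perp:=(-\zeta_2,\zeta_1)$ lies in $K\cup(-K)$, at a.e. time and then at every time by continuity.

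Consider an interval on which $\zeta\ne0$. After exchanging the curves if necessary, $\zeta^\perp\in K$ throughout it. We have $\det(p_i,\zeta^\perp)=\langle p_i,\zeta\rangle$, and $\dot x_i$ is a positive multiple of $\nu(p_i)$. So (5.1) yields
$$\frac d{dt}\|\zeta^\perp\|_*=\det\big(\dot x_2,\nu(\zeta^\perp)\big)-\det\big(\dot x_1,\nu(\zeta^\perp)\big)\le0.$$
Hence $\zeta$ cannot leave $0$. ∎

## 6. Proof of Theorem B(1)

We use the following standard facts [8].

* The solution is given by the Hopf–Lax formula $\phi(t,x)=\min_y\{\phi(0,y)+tL(\frac{x-y}t)\}$.
* The set $D^+\phi(t,x)$ is the convex hull of the covectors $(-H(p),p)$, where $p=\nabla L(\frac{x-y}t)$ and $y$ is a minimizer.
* Near $(t_0,x_0)$, for all $P\in D^+\phi(Z)$,
$$\phi(Z')\le\phi(Z)+P\cdot(Z'-Z)+C_0|Z'-Z|^2.\tag{6.1}$$

Let $x_1,x_2$ be strict characteristics issuing from $(t_0,x_0)$. It suffices to show that they agree for a short time. Write $Z_i=(t,x_i)$ and $v_i=\dot x_i$, and let $P_i=(q_i,p_i)$ be the minimizing supergradient. Set
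$$e_i=-q_i-H(p_i)\ge0,\qquad\zeta=x_2-x_1,\qquad g=(p_1-p_2)\cdot\zeta+2C_0|\zeta|^2 .$$
The function $g$ is the sum of the two nonnegative defects in (6.1) between $Z_1(t)$ and $Z_2(t)$.

If $H$ is quadratic, then $\frac d{dt}(D^2L\,\zeta\cdot\zeta)=2(p_2-p_1)\cdot\zeta\le4C_0|\zeta|^2$, and Gronwall's lemma applies. This is the known argument.

Now let $d\le2$. The statements below hold for a.e. $t$ near $t_0$ and for small $h>0$, with constants independent of $t$ and $h$. The Young gap $B(p,v)=H(p)+L(v)-p\cdot v$ is comparable to $|\nabla H(p)-v|^2$ on bounded sets, and
$$P_i(t)\cdot(1,v)=L(v)-e_i(t)-B(p_i(t),v).\tag{6.2}$$

**Step 1: one curve.** Drop the index and put $R=x(t+h)-x(t)-hv(t)$. By Carathéodory's theorem, $P(t)$ is a convex combination of at most four covectors $P^k=(-H(p^k),p^k)$ coming from minimizers. All of them have the same product with $\dot Z(t)$. Hence $B(p^k,v(t))=e(t)$, and $|p^k-p(t)|^2\asymp e(t)$.

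Use the minimizer belonging to $P^k$ as a competitor at $Z(t+h)$. Taylor's formula for $L$ gives
$$\phi(Z(t+h))-\phi(Z(t))\le P^k\cdot\big(Z(t+h)-Z(t)\big)+C\big|R+h\big(v(t)-\nabla H(p^k)\big)\big|^2 .$$
By (2.1) and (6.2), this implies
$$-(p^k-p(t))\cdot R\le\int_t^{t+h}\big[e(s)-e(t)-B(p(t),v(s))\big]ds+C|R|^2+Ch^2e(t).$$
Also $|R|^2\lesssim h\int_t^{t+h}B(p(t),v(s))\,ds$. So for small $h$ and some $c>0$,
$$-(p^k-p(t))\cdot R+\frac{c|R|^2}h\le\int_t^{t+h}(e(s)-e(t))\,ds+Ch^2e(t).\tag{6.3}$$

Averaging with the weights of the convex combination removes the first term. Dividing by $h^2$ and letting $h\to0$ then gives $e'+2Ce\ge0$ in distributions. So $\lambda(t)=\exp((2C+1)t)\,e(t)$ has a bounded nondecreasing representative with $\lambda(t+h)\ge(1+h)\lambda(t)$.

Put $\mu=\lambda(t+h)-\lambda(t)$. Then $|e(s)-e(t)|\lesssim\mu$ for a.e. $s\in[t,t+h]$, and the right side of (6.3) is $O(h\mu)$. The numbers $(p^k-p(t))\cdot R$ have weighted mean zero and are at least $-Ch\mu$. Choose $k$ with weight at least $1/4$, and put $\mathbf n=p^k-p(t)$. We obtain
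$$|R|\lesssim h\sqrt\mu,\qquad|\mathbf n\cdot R|\lesssim h\mu,\qquad|\mathbf n|^2\asymp\lambda(t).\tag{6.4}$$

From now on $R,\mu,\mathbf n$ refer to $x_1$. By (6.1), $(p^k-p_1)\cdot\zeta\ge-g$ for every $k$. The same averaging argument gives
$$|\mathbf n\cdot\zeta|\le3g.\tag{6.5}$$

**Step 2: two curves.** Assume $|\zeta(t)|\le h$, and set
$$\delta(t)=h+\sum_i\Big(\sqrt{\lambda_i(t+h)}-\sqrt{\lambda_i(t)}\Big),\qquad\Theta=g(t)+h\,\delta(t).$$
Follow the tangent plane at $Z_i(t)$ along $Z_j$. By (2.1), (6.1) and (6.2),
$$\int_t^{t+h}B(p_i(t),v_j(s))\,ds\le g(t)+\int_t^{t+h}(e_j(s)-e_i(t))\,ds+Ch^2\le h\big(e_j(t)-e_i(t)\big)+C\Theta .$$
The left side is nonnegative, so $h|e_1(t)-e_2(t)|\lesssim\Theta$. Hence, for all $i,j\in\{1,2\}$,
$$\int_t^{t+h}\Big(|e_i(t)-e_j(s)|+|v_i(t)-v_j(s)|^2\Big)ds\lesssim\Theta.\tag{6.6}$$
In particular, $|v_1(t)-v_2(t)|^2\lesssim g(t)/h+\delta(t)$. Letting $t\downarrow t_0$ and then $h\to0$ gives
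$$\operatorname*{ess\,lim}_{t\downarrow t_0}|v_1(t)-v_2(t)|=0.\tag{6.7}$$

**Step 3: the two-dimensional estimate.** Still assuming $|\zeta(t)|\le h$, we show that
$$|R|\,|\zeta(t)|\lesssim h\Theta+\int_t^{t+h}g.\tag{6.8}$$
Let $G=D^2L(v_1(t))$. In the plane, $|R||\zeta|\lesssim|\det(R,\zeta)|+|GR\cdot\zeta|$. For $d=1$ the determinant term is absent.

*The determinant.* If $\mu=0$, then $R=0$. Otherwise (6.4) and (6.5) give
$$(|\mathbf n|+\sqrt\mu)\,|\det(R,\zeta)|\le|\mathbf n\cdot R||\zeta|+|\mathbf n\cdot\zeta||R|+\sqrt\mu\,|R||\zeta|\lesssim h^2\mu+hg\sqrt\mu .$$
We have $|\mathbf n|+\sqrt\mu\gtrsim\sqrt{\lambda_1(t+h)}$ and $\mu/\sqrt{\lambda_1(t+h)}\le2\delta$. So $|\det(R,\zeta)|\lesssim h\Theta$.

*The inner product.* Put
$$I_i=\int_t^{t+h}(p_i(s)-p_1(t))\cdot\zeta(t)\,ds.$$
Taylor's formula for $\nabla L$ and (6.6) give $GR\cdot\zeta(t)=I_1+O(h\Theta)$.

By (6.1), supergradients $P,P'$ at $Z,Z'$ satisfy $(P-P')\cdot(Z-Z')\le2C_0|Z-Z'|^2$. Apply this to the pairs $Z_1(s),Z_2(t)$ and $Z_2(s),Z_1(t)$:
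$$-(p_1(s)-p_2(t))\cdot\zeta(t)\le\big|(P_1(s)-P_2(t))\cdot(Z_1(s)-Z_1(t))\big|+Ch^2,$$
$$(p_2(s)-p_1(t))\cdot\zeta(t)\le\big|(P_2(s)-P_1(t))\cdot(Z_2(s)-Z_2(t))\big|+Ch^2.$$
By (6.2),
$$|(P_i(s)-P_j(t))\cdot\dot Z_i(s')|\lesssim|e_i(s)-e_j(t)|+|v_i(s)-v_j(t)|^2+|v_i(s')-v_j(t)|^2 .$$
By (6.6), the integral of this over $s,s'\in[t,t+h]$ is $O(h\Theta)$. Using also $(p_1-p_2)\cdot\zeta\le g$ and $h^2\le\Theta$, we obtain
$$I_1\ge-Ch\Theta,\qquad I_2\le Ch\Theta.$$
Finally, replacing $\zeta(t)$ by $\zeta(s)$ in the integrand of $I_1-I_2$ gives
$$I_1-I_2\le\int_t^{t+h}g+C\Big(\int_t^{t+h}|v_1-v_2|\Big)^2\le\int_t^{t+h}g+Ch\Theta .$$
These three inequalities bound $|I_1|$, and (6.8) follows.

**Step 4: conclusion.** Define
$$\bar v(t)=\frac2{h^2}\int_t^{t+h}(t+h-s)\,v_1(s)\,ds,\qquad\mathcal E(t)=D^2L(\bar v(t))\,\zeta(t)\cdot\zeta(t).$$
Then $\dot{\bar v}=2R/h^2$. By (6.6), $|v_i(t)-\bar v(t)|^2\lesssim\Theta/h$, so
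$$D^2L(\bar v)(v_2-v_1)=p_2-p_1+O(\Theta/h).$$
Together with (6.8), this gives a constant $C_1\ge1$ such that, whenever $|\zeta(t)|\le m\le h$,
$$\dot{\mathcal E}\le-2g+C_1\frac mh\Big(g+h\delta+\frac1h\int_t^{t+h}g\Big).\tag{6.9}$$

Suppose the curves agree on no initial interval. Then there are times $T\downarrow t_0$ with $m:=|\zeta(T)|=\max_{[t_0,T]}|\zeta|>0$. Take $h=C_1m$. By (6.7), $h=o(T-t_0)$. Integrating (6.9) over $[t_0,T-h]$ gives
$$\mathcal E(T-h)\le\int_{T-h}^Tg+h\int_{t_0}^{T-h}\delta .$$
By (6.7), $g=o(m)$ a.e. on $[t_0,T]$, uniformly. By monotonicity of $\lambda_i$,
$$\int_{t_0}^{T-h}\delta\le h\Big[T-t_0+\sum_i\Big(\sqrt{\lambda_i(T)}-\sqrt{\lambda_i(t_0+)}\Big)\Big]=o(h).$$
So $\mathcal E(T-h)=o(m^2)$. But (6.7) also gives $|\zeta(T-h)|\ge m-o(h)$, so $\mathcal E(T-h)\gtrsim m^2$. This contradiction proves the theorem. ∎

The equation is essential when $d=2$. For every non-quadratic $H$ on $\mathbb R^2$, Proposition 1 gives a concave function of $(t,x)$, not a solution, whose strict characteristics branch.

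## References

1. L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
2. D. Azagra, E. Le Gruyer, C. Mudarra, Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of 1-jets in Hilbert and superreflexive spaces, *J. Funct. Anal.* 274 (2018), 3003–3032.
3. I. A. Bogaevsky, Discontinuous gradient differential equations and trajectories in the calculus of variations, *Sb. Math.* 197 (2006).
4. T. Z. Boulmezaoud, A. Daniilidis, T. M. Lê, A convexity criterion via the De Giorgi slope, arXiv:2606.01154.
5. H. Brézis, *Opérateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert*, North-Holland, 1973.
6. P. Cannarsa, W. Cheng, Local singular characteristics on $\mathbb R^2$, *Boll. Unione Mat. Ital.* 14 (2021).
7. P. Cannarsa, W. Cheng, J. Hong, K. Wang, Variational construction of singular characteristics and propagation of singularities, arXiv:2409.00961.
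8. P. Cannarsa, C. Sinestrari, *Semiconcave Functions, Hamilton–Jacobi Equations, and Optimal Control*, Birkhäuser, 2004.
9. P. Cannarsa, Y. Yu, Singular dynamics for semiconcave functions, *J. Eur. Math. Soc.* 11 (2009), 999–1024.
10. W. Cheng, J. Hong, Recent progress in generalized Hamiltonian gradient flow: Singularities, arXiv:2605.04658.
11. E. Durand-Cartagena, A. Lemenant, Self-contracted curves are gradient flows of convex functions, *Proc. Amer. Math. Soc.* 147 (2019), 2517–2531.
12. K. Khanin, A. Sobolevski, On dynamics of Lagrangian trajectories for Hamilton–Jacobi equations, *Arch. Ration. Mech. Anal.* 219 (2016), 861–885.
13. K. Nomizu, T. Sasaki, *Affine Differential Geometry*, Cambridge University Press, 1994.
14. S. Ohta, How does the contraction property fail for convex functions on normed spaces?, arXiv:2311.15152.
15. S. Ohta, K.-T. Sturm, Non-contraction of heat flow on Minkowski spaces, *Arch. Ration. Mech. Anal.* 204 (2012); arXiv:1009.2312.
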